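\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\title{Garsia's conjecture fails by a power of $\log N$,\\
and quantitative divergence in Kolmogorov's\\ rearrangement problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Lewko recently disproved Garsia's conjecture by constructing $N$-term orthonormal systems whose maximal partial sum operator has norm at least $c\log\log N$ in every ordering. We construct systems for which this norm is at least $c(\log N)^{1/4}$ in every ordering. We also show that every system has an ordering with norm $O(\sqrt{\log N}\log\log N)$, which answers a question of Lewko. For $\pm1$-valued systems we raise his lower bound on a set of fixed measure from $(\log\log N)^{1/2}$ to $(\log\log N)^{1-o(1)}$, and we prove a corresponding theorem on almost everywhere divergence. In these last two results the exponents are optimal.
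\end{abstract}

\section{Introduction}

Let $\Phi=(\phi_n)_{n=1}^N$ be an orthonormal system (ONS) on a probability space $(\Omega,\mu)$. For a permutation $\tau$ of $[N]=\{1,\dots,N\}$ put
\[
 \M_\tau a=\max_{k\le N}\Big|\sum_{j\le k}a_{\tau(j)}\phi_{\tau(j)}\Big|,\qquad
 \|\M_\tau\|=\sup_{\|a\|_2=1}\|\M_\tau a\|_{L^2},\qquad
 \Gamma(N)=\sup_\Phi\min_\tau\|\M_\tau\|.
\]
Garsia \cite{Ga} conjectured that $\Gamma$ is bounded. Kolmogorov's problem asks whether every infinite ONS has an ordering in which all square-summable series converge almost everywhere. Throughout, $c$ and $C$ are positive absolute constants.

\paragraph{Known results.}
The Rademacher--Menshov inequality (see \cite{KS}) gives $\|\M_\tau\|\le C\log N$ for every $\tau$. Bourgain \cite{Bo} proved that a system with $|\phi_n|\le A$ has an ordering with
\begin{equation}\label{eq:bourgain}
 \|\M_\tau\|\le C_A\log\log N.
\end{equation}
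Lewko \cite{Le} answered both Garsia's and Kolmogorov's questions in the negative. He constructed $\pm1$-valued systems for which every ordering admits a unit vector $a$ with
\begin{equation}\label{eq:lewko}
 \|\M_\tau a\|_{L^2}\ge c\log\log N,\qquad
 \mu\{\M_\tau a>c\sqrt{\log\log N}\}\ge\tfrac1{24}.
\end{equation}
He also constructed a complete $\pm1$-valued ONS in which every ordering admits an almost everywhere divergent square-summable series. To our knowledge these are the best previous results. They give $c\log\log N\le\Gamma(N)\le C\log N$, and Lewko asks \cite[Section 6]{Le} whether $\Gamma(N)=o(\log N)$.

\paragraph{New results.}
Our first theorem improves both bounds on $\Gamma$ and answers that question.

\begin{theorem}\label{thm:general}
For all large $N$,
\[
 c(\log N)^{1/4}\le\Gamma(N)\le C(\log N)^{1/2}\log\log N.
\]
The lower bound holds with real functions and real coefficients. For any given ONS, a uniformly random ordering satisfies the upper bound with probability at least $1-1/N$.
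\end{theorem}

By \eqref{eq:bourgain}, systems giving this lower bound cannot be uniformly bounded. In particular, Bourgain's theorem is false for general orthonormal systems.

Our second theorem strengthens both parts of \cite[Theorem 1]{Le}, and the second estimate in \eqref{eq:lewko}, within the class of $\pm1$-valued systems. For large $N$ write
\[
 \lambda(N)=\frac{\log\log N}{\log\log\log N}.
\]

\begin{theorem}\label{thm:signs}
\begin{enumerate}
\item[(a)] For all large $N$ there is a $\pm1$-valued $N$-term ONS such that every permutation $\tau$ admits a real unit vector $a$ with $\mu\{\M_\tau a\ge c\lambda(N)\}\ge1/3$.
\item[(b)] There is a complete $\pm1$-valued ONS $(\psi_n)_{n\ge1}$ with the following property. For every positive nondecreasing sequence $w(n)=o(\lambda(n)^2)$ and every permutation $\tau$ of $\mathbb N$, there are real $a_n$ such that
\[
 \sum_n a_n^2w(n)<\infty\qquad\text{and}\qquad
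 \sup_k\Big|\sum_{j\le k}a_{\tau(j)}\psi_{\tau(j)}\Big|=\infty\quad\text{a.e.}
\]
\end{enumerate}
\end{theorem}

Both parts are optimal up to the triple logarithm in $\lambda$. For (a) this follows from \eqref{eq:bourgain}. For (b), reorder each dyadic block of a uniformly bounded ONS according to \eqref{eq:bourgain}, and suppose that $\sum|a_n|^2(\log\log n)^2<\infty$. The maximal functions of the blocks are then square-summable in $L^2$, and the series of block sums converges almost everywhere by the Rademacher--Menshov theorem. So the reordered series converges almost everywhere.

Theorem~\ref{thm:signs} follows from a combinatorial lemma of Lewko and a new example for the Walsh characters $\chi_p(x)=(-1)^{p\cdot x}$.

\begin{theorem}\label{thm:walsh}
For all large $n$ there are $s\le Cn\log n$, an ordering $p_1,\dots,p_m$ of $\F_2^s$, where $m=2^s$, and real $b_j$ with $\sum b_j^2=1$, such that
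\[
 \max_{k\le m}\Big|\sum_{j\le k}b_j\chi_{p_j}\Big|\ge\frac n{60}\ge\frac{c\log m}{\log\log m}
\]
outside a set of measure $O(1/n)$.
\end{theorem}

The previous bound on a set of fixed measure was $c\sqrt{\log m}$, due to Bochkarev \cite{Bc}. Theorem~\ref{thm:walsh} also bears on Ul'yanov's problem of finding the optimal Weyl multiplier for all rearrangements of the Walsh system. The known range was from $\log n$ to $\log^2n$ (see \cite{Ka26}). At the end of Section~\ref{sec:signs} we deduce that no sequence $o((\log n/\log\log n)^2)$ is such a multiplier.

We do not determine the exact order of $\Gamma(N)$, nor whether the triple logarithm is needed. The three sections below are independent of one another.

\section{The lower bound in Theorem~\ref{thm:general}}

Given an ordering, we will build a martingale with $D$ steps whose differences are sums of functions of our system. All terms of a given difference will come before the terms of the later differences where that difference is positive, and after them elsewhere. A suitable partial sum then collects only the positive differences. This is the mechanism in the rearrangements of the Haar system by Ul'yanov and Olevskii (see \cite{KS}), and it gives norm $c\sqrt D$. Our task is to make it available in \emph{every} ordering of a single system with $\exp(O(D^2))$ terms.

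\subsection{Lines and planes}

We need a ``double sampler'' in the sense of Dinur and Kaufman \cite{DK}. We obtain it from the groups of Kaufman and Oppenheim \cite{KO}, using the method of angles between invariant subspaces (see \cite{EJ}). Families of sets below are indexed, so repeated sets count as different members.

\begin{lemma}\label{lem:sampler}
Let $q\ge16$ be a power of two and let $n\ge4$ be even. There is a set $Y$ with $q^{n/2-6}\le|Y|\le q^{16n}$, and two families of subsets of $Y$, called lines and planes, with the following properties.
\begin{enumerate}
\item[(i)] All lines have the same size, and so do all planes. Both sizes are powers of two and are at most $q^6$.
\item[(ii)] Every point lies in exactly $q^6$ lines and $q^7-q^6$ planes.
\item[(iii)] Let $\mathcal E$ consist of at least a fraction $\rho>0$ of the lines. For all but a fraction at most $256/(q\rho)$ of the planes $\beta$, there is a function
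\[
 W=\sum_{\ell\in\mathcal E,\ \ell\subseteq\beta}c_\ell\one_\ell,\quad c_\ell\ge0,
 \qquad\text{with}\qquad \E_{y\in\beta}|W(y)-1|\le\tfrac12.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The group.} Consider $4\times4$ matrices over $R=\F_q[t]/(t^n)$, with indices modulo $4$ and matrix units $e_{i,j}$. For $a\in\F_q$ let
\[
 x_i(a)=1+at\,e_{i,i+1},\qquad z_i(a)=1+at^2e_{i,i+2}.
\]
Let $G$ be generated by the four groups $X_i=\{x_i(a):a\in\F_q\}$. Direct multiplication shows that $X_i$ commutes with $X_{i+2}$, that $z_i(a)$ commutes with $X_i$ and $X_{i+1}$, and that
\begin{equation}\label{eq:heis}
 x_i(a)x_{i+1}(b)=z_i(ab)x_{i+1}(b)x_i(a).
\end{equation}
Since $G\subseteq1+tM_4(R)$, its order is a power of two and is at most $q^{16n}$. For odd $k$, the commutator of $1+at^ke_{0,k}$ with $z_k(1)$ is $1+at^{k+2}e_{0,k+2}$. Hence $G$ contains $1+at^ke_{0,k}$ for all odd $k<n$ and all $a$. Multiplying these elements gives $|G|\ge q^{n/2}$.

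Put
\[
 H_L=X_0X_2,\qquad H_P=\langle X_3,X_0,X_1\rangle,\qquad H_Y=\langle X_1,X_2,X_3\rangle.
\]
After a cyclic shift of indices, each of $H_P,H_Y$ consists of upper unitriangular matrices with $(j,k)$ entry in $t^{k-j}\F_q$. So all three groups have order at most $q^6$.

Let $Y=G/H_Y$, with quotient map $\pi$. Each coset $gH_L$ defines a line $\pi(gH_L)$, and each coset $gH_P$ defines a plane $\pi(gH_P)$. As $X_2\subseteq H_Y$,
\begin{equation}\label{eq:contain}
 \pi(gH_L)=\pi(gX_0)\subseteq\pi(gH_P).
\end{equation}
For $H=H_L$ or $H_P$, the sets $\pi(gH)$ have size $|H|/|H\cap H_Y|$, and each point lies in $|H_Y|/|H\cap H_Y|$ of them. Both numbers divide $q^6$. This gives (i). We get (ii) by repeating all lines equally often, and likewise all planes.

\emph{A spectral estimate.} Let $G$ act on $L^2(G)$ by right translations. Let $E_i$ be the orthogonal projection that averages over $X_i$, and put $P_i=1-E_i$ and $\varepsilon=q^{-1/2}\le1/4$. The projections $E_i$ and $E_{i+2}$ commute.

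To compare $E_i$ with $E_{i+1}$, decompose $L^2(G)$ into the subspaces on which $z_i(a)$ acts by an additive character $\chi(a)$. Both projections preserve these subspaces. If $\chi$ is trivial, they commute there. Otherwise \eqref{eq:heis} gives $E_ix_{i+1}(b)E_i=\chi(ab)E_ix_{i+1}(b)E_i$ for all $a$, so this operator vanishes when $b\ne0$. On such a subspace $E_iE_{i+1}E_i=E_i/q$. Hence $\|E_iE_{i+1}\|\le\varepsilon$ and $\|E_i+E_{i+1}\|\le1+\varepsilon$ there. In both cases
\[
 \|[E_i,E_{i+1}]\|\le2\varepsilon,\qquad (P_i+P_{i+1})^2\ge(1-\varepsilon)(P_i+P_{i+1}).
\]
The second inequality says that $P_iP_{i+1}+P_{i+1}P_i\ge-\varepsilon(P_i+P_{i+1})$. Also $P_iP_{i+2}\ge0$. So $\Delta=\sum_iP_i$ satisfies $\Delta^2\ge(1-2\varepsilon)\Delta\ge\Delta/2$. Its kernel consists of the constants, and therefore $\Delta\ge1/2$ on functions of mean zero.

Let $f$ have mean zero and be $H_L$-invariant, and let $h=E_1E_3f$. Then $P_1h=P_3h=0$. For $i=0,2$ we have $\|P_ih\|=\|[P_i,E_1E_3]f\|\le4\varepsilon\|f\|$. Thus
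\begin{equation}\label{eq:spectral}
 \|E_1E_3f\|^2\le2\langle\Delta h,h\rangle\le\frac{64}q\|f\|^2.
\end{equation}

\emph{Proof of (iii).} Take the union of those cosets $gH_L$ for which some copy of the corresponding line lies in $\mathcal E$. Let $F$ be its indicator function, normalized to have mean one. Then $\E F^2\le1/\rho$. For a coset $Q=gH_P$ with plane $\beta=\pi(Q)$, define
\[
 W(y)=|\beta|\,\E_{h\in Q}F(h)\one_{\{\pi(h)=y\}}.
\]
Replacing $h$ by $hx$ and averaging over $x\in X_0$ gives
\[
 W=|\beta|\,\E_{h\in Q}F(h)\frac{\one_{\pi(hX_0)}}{|\pi(hX_0)|}.
\]
By \eqref{eq:contain}, $W$ has the required form. For $y\in\beta$, the value $W(y)$ is the average of $F$ over $Q\cap\pi^{-1}(y)$. These sets are exactly the left cosets of $H_P\cap H_Y$, a group containing $X_1X_3$. By Jensen's inequality and \eqref{eq:spectral},
\[
 \E_Q\E_{y\in\beta}|W(y)-1|^2\le\|E_1E_3(F-1)\|^2\le\frac{64}{q\rho}.
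\]
Markov's inequality and the Cauchy--Schwarz inequality now give (iii).
\end{proof}

\subsection{The system}

Let $D$ be a large integer. Apply Lemma~\ref{lem:sampler} with $q=16^D$ and $n=200D$. Call the lines and planes \emph{blocks}. Every point lies in $d=q^7$ blocks. Let
\[
 X=\{(\beta,k):\beta\text{ a block},\ 1\le k\le|\beta|\},\qquad
 I=\{(\beta,k)\in X:\beta\text{ a line}\}.
\]
Write $\beta(e)$ for the block of $e\in X$. Then $|X|=d|Y|\ge q^{100D}$. Our system will be indexed by $I$. Its size $N=|X|/q=q^6|Y|$ is divisible by $4^D$ and satisfies
\begin{equation}\label{eq:size}
 \log N\le CD^2.
\end{equation}
For the rest of this section, norms of vectors are Euclidean and $\delta_e$ denotes a standard basis vector.

Since $|\beta|$ and $d$ are powers of two, we can choose the following Hadamard bases. For each block $\beta$, let $(g_{\beta,k})_k$ be an orthonormal basis of $\R^\beta$ with entries $\pm|\beta|^{-1/2}$, extended by zero to $Y$. For each $y\in Y$, let $(h_{y,\beta})_{\beta\ni y}$ be an orthonormal basis of $\R^d$ with entries $\pm d^{-1/2}$. The vectors
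\[
 u_{(\beta,k)}(y,j)=g_{\beta,k}(y)h_{y,\beta}(j)\qquad(\text{zero if }y\notin\beta)
\]
form an orthonormal basis of $\R^{Y\times[d]}$. Given a bijection $\sigma:Y\times[d]\to X$, define an orthogonal matrix $U$ on $\R^X$ by $U(\sigma(y,j),e)=u_e(y,j)$.

Call the elements of $\sigma(\beta(e)\times[d])$ the \emph{children} of $e$. The vector $U\delta_e$ is supported on the children of $e$ and has constant modulus there. A \emph{path} is a sequence $e_0,\dots,e_k$ in which each term is a child of the preceding one. Call $e_0$ \emph{tree-like} if distinct paths from $e_0$ of lengths $0\le k\le2D$ always end at elements with disjoint blocks.

\begin{lemma}
One can choose $\sigma$ so that at most a fraction $1/q$ of $X$ is not tree-like.
\end{lemma}

\begin{proof}
Fix $e_0$ and choose $\sigma$ uniformly at random. An element has at most $q^{13}$ children, so there are at most $L=2q^{26D}$ paths to consider. At most $q^{19}$ elements of $X$ have a block meeting a given block.

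Explore the paths in order of length, revealing one value of $\sigma$ at a time, and stop when a new block meets an earlier one. Until then the blocks are disjoint, so every query to $\sigma$ is new and its answer is uniform among the unused values. The probability of stopping is at most $L^2q^{19}/(|X|-L)\le1/q$. Now average over $e_0$.
\end{proof}

Fix such a $\sigma$. Let $P$ be the coordinate projection of $\R^X$ onto $\R^I$, and put
\[
 V=U(1-P),\qquad T=\frac1{\sqrt D}\sum_{l=0}^{D-1}V^lU\big|_{\R^I}\ :\ \R^I\to\R^X.
\]
Since $UPU^*=1-VV^*$, the operators $A_l=V^lUP$ satisfy
\[
 \sum_{l<D}A_lA_l^*=1-V^D(V^*)^D\le1.
\]
So the row operator $(A_0,\dots,A_{D-1})$ is a contraction. Applying it to $D^{-1/2}(a,\dots,a)$ shows that $\|T\|\le1$. Give the disjoint union $\Omega=X\sqcup I$ the uniform probability measure. The functions
\[
 \phi_i=\sqrt{|\Omega|}\,\big(T\delta_i,\ (1-T^*T)^{1/2}\delta_i\big),\qquad i\in I,
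\]
form a real ONS on $\Omega$.

\subsection{Every ordering has large norm}

Fix an ordering $\tau$ and use it to identify $I$ with $[N]$. For $a\in\R^I$,
\begin{equation}\label{eq:reduce}
 \|\M_\tau a\|_{L^2}^2\ge\sum_{z\in X}\max_{t\le N}|T(a\one_{[1,t]})(z)|^2.
\end{equation}

\emph{Step 1: intervals.} We attach an interval $J_v\subseteq[N]$ to each binary word $v$ of length at most $D$. Let $J_\emptyset=[N]$. If $v$ has length less than $D$, split $J_v$ into four equal intervals and call the first three, from left to right,
\[
 J_{v0},\qquad M_v,\qquad J_{v1}.
\]
There are fewer than $2^D$ intervals $M_v$, each of size at least $4^{-D}N$. Every line has the same number of indices, so $\mathcal E_v=\{\beta(i):i\in M_v\}$ contains at least a fraction $4^{-D}$ of the lines. Call a plane \emph{bad} if the conclusion of Lemma~\ref{lem:sampler}(iii) fails for some $\mathcal E_v$. The fraction of bad planes is at most $2^D\cdot256\cdot4^D/q=256\cdot2^{-D}$.

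\emph{Step 2: the root.} Let $Z\subseteq X$ consist of $I$, the elements whose block is a bad plane, and the elements that are not tree-like. Then $|Z|\le258\cdot2^{-D}|X|$.

Consider the random walk $e_0,e_1,\dots$ that moves to a uniformly chosen child. Its transition probabilities are $U(e',e)^2$. Since $U$ is orthogonal, the uniform measure on $X$ is stationary. So we can fix a starting point $e_0$ from which
\begin{equation}\label{eq:survive}
 \mathbb P\{e_k\in Z\text{ for some }0\le k<D\}\le\eta:=258D2^{-D}.
\end{equation}
As $\eta<1$, we have $e_0\notin Z$, and so $e_0$ is tree-like. Its descendants up to depth $2D$ form a tree. For a node $e$ with path $e_0,\dots,e_k=e$ put
\[
 b(e)=\prod_{j<k}U(e_{j+1},e_j).
\]
Then $b(e)^2$ is the probability of this path. Call $e$ \emph{active} if $k<D$ and none of $e_0,\dots,e_k$ is in $Z$.

\emph{Step 3: the coefficients.} Working down the tree, we define a vector $\alpha_e\in\R^I$ for each active node $e$, and a word $v(e')$ for each of its children $e'$. Start with $v(e_0)=\emptyset$.

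Let $e$ be active, with word $v=v(e)$. Its block $\beta$ is a plane that is not bad. Take $W=\sum c_\ell\one_\ell$ from Lemma~\ref{lem:sampler}(iii) for $\mathcal E_v$. For each line $\ell$ in this sum choose $i_\ell\in M_v$ with $\beta(i_\ell)=\ell$. For signs $\epsilon_\ell$ to be chosen, put
\[
 \alpha_e=\sum_\ell\epsilon_\ell\Big(\frac{c_\ell|\ell|}{|\beta|}\Big)^{1/2}\delta_{i_\ell}.
\]
Then $\|\alpha_e\|^2=\E_{y\in\beta}W(y)\le3/2$. Since all these lines lie in $\beta$, each $U\delta_{i_\ell}$ is supported on children of $e$. For a child $e'=\sigma(y,j)$ define
\[
 r(e')=\frac{(U\alpha_e)(e')}{U(e',e)}=\sum_{\ell\ni y}\pm\epsilon_\ell\sqrt{c_\ell},
\]
where the signs $\pm$ do not depend on the $\epsilon_\ell$.

For independent random $\epsilon_\ell$, Khintchine's inequality gives $\E_\epsilon|r(e')|\ge\sqrt{W(y)/3}$. Also $\E_{y\in\beta}\sqrt{W(y)}\ge1/2$, because $\sqrt W\ge1-|W-1|$. So we can fix the signs so that the average of $|r|$ over the children of $e$ is at least $1/4$. The average of $r$ is $\langle U\alpha_e,U\delta_e\rangle=0$, since $e\notin I$. The average of $r^2$ is $\|\alpha_e\|^2$. Writing $r_+=\max(r,0)$, we obtain
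\begin{equation}\label{eq:moments}
 \E_{e'}r(e')_+\ge\tfrac18,\qquad\E_{e'}r(e')^2\le\tfrac32.
\end{equation}
Set $v(e')=v1$ if $r(e')>0$, and $v(e')=v0$ otherwise.

Now let
\[
 a=\sum_{e\text{ active}}b(e)\alpha_e.
\]
Different active nodes have disjoint planes, so the vectors $\alpha_e$ have disjoint supports. At each depth the numbers $b(e)^2$ sum to one. Hence
\begin{equation}\label{eq:anorm}
 \|a\|^2\le\tfrac32D.
\end{equation}

\emph{Step 4: the partial sums.} Let $z$ be a child of an active node, with path $e_0,\dots,e_m=z$, where $1\le m\le D$. Choose $t\in J_{v(z)}$. We claim that
\begin{equation}\label{eq:key}
 T(a\one_{[1,t]})(z)=\frac{b(z)}{\sqrt D}\sum_{k=1}^mr(e_k)_+.
\end{equation}
For active $e$, the vector $V^lU(\alpha_e\one_{[1,t]})$ is supported on the descendants of $e$ that are $l+1$ generations below it. These have depth less than $2D$. Since $e_0$ is tree-like, the only terms that contribute at $z$ have $e=e_k$ and $l=m-k-1$ for some $0\le k<m$.

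The vector $\alpha_{e_k}$ is supported in $M_{v(e_k)}$, and $t\in J_{v(e_{k+1})}$. By the definition of the words, $\alpha_{e_k}\one_{[1,t]}$ equals $\alpha_{e_k}$ if $r(e_{k+1})>0$, and vanishes otherwise. Finally $e_0,\dots,e_{m-1}\notin I$, so $V$ and $U$ have the same entries along the path. Therefore
\[
 b(e_k)\,(V^{m-k-1}U\alpha_{e_k})(z)=r(e_{k+1})\,b(z).
\]
Summing over $k$ proves \eqref{eq:key}.

\emph{Step 5: conclusion.} Run the random walk from $e_0$. For $1\le k\le D$ let $R_k=r(e_k)_+$ if $e_{k-1}$ is active, and $R_k=0$ otherwise. Let $\mathcal A$ be the event that $e_{D-1}$ is active. By \eqref{eq:survive}, \eqref{eq:moments} and the Cauchy--Schwarz inequality,
\[
 \E R_k\one_{\mathcal A}\ge\frac{1-\eta}8-\sqrt{\frac{3\eta}2}\ge\frac1{10}
\]
for large $D$. Nodes of the tree are distinct elements of $X$, so \eqref{eq:reduce} and \eqref{eq:key} give
\[
 \|\M_\tau a\|_{L^2}^2\ge\frac1D\sum_{m=1}^D\E\Big(\one_{\mathcal A}\sum_{k\le m}R_k\Big)^2
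 \ge\frac1D\sum_{m=1}^D\frac{m^2}{100}\ge\frac{D^2}{300}.
\]
With \eqref{eq:anorm} this yields $\|\M_\tau\|^2\ge D/450$ for every $\tau$.

The function $\Gamma$ is nondecreasing, since we may add independent random signs to a system and give them coefficient zero. By \eqref{eq:size}, $\Gamma(N)\ge c(\log N)^{1/4}$ for all large $N$.\qed

\section{The upper bound in Theorem~\ref{thm:general}}

Like Bourgain \cite{Bo}, we use a random ordering. The next lemma is a form of Talagrand's theorem \cite{Ta} on random restrictions of operators into smooth spaces. We need its dependence on $p$, so we give a proof. The proof uses the standard potential argument for mirror descent.

\begin{lemma}\label{lem:restrict}
Let $N$ be large, let $2\le p<\infty$, and let $B$ be the real space $L^2(\mu;\ell_p^K)$. Let $T:\ell_2^N\to B$ be linear, with $\|T\delta_i\|\le1$ for all $i$. Let $I\subseteq[N]$ contain each index independently with probability $\rho\in(0,1/2]$. With probability at least $1-N^{-10}$,
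\[
 \|T|_{\R^I}\|^2\le1+\frac{C\log N}{\log(1/\rho)}\big(p+\sqrt\rho\,\|T\|^2\big).
\]
\end{lemma}

\begin{proof}
Let $Jx\in B^*$ be half the derivative of $\|x\|^2$. Then $\|Jx\|=\|x\|$ and
\begin{equation}\label{eq:smooth}
 \|x+y\|^2\le\|x\|^2+2\langle Jx,y\rangle+p\|y\|^2.
\end{equation}
Indeed, in $\ell_p^K$ the second derivative of $t\mapsto\|x+ty\|_p^2$ is at most $2(p-1)\|y\|_p^2$ by H\"older's inequality, and integrating the resulting bound over $\Omega$ gives \eqref{eq:smooth}.

Put $x_i=T\delta_i$ and $j_0=\lceil\log_2N\rceil$. Call the vectors $\pm2^{-j}x_i/p$, with $i\le N$ and $1\le j\le j_0$, \emph{steps}. There are at most $N^2$ of them. For $\|x\|\le2$ let
\[
 A_j(x)=\{i:|\langle Jx,x_i\rangle|>2^{-j}\}.
\]
Since $\|T^*Jx\|_2\le2\|T\|$, we have $|A_j(x)|\le4^{j+1}\|T\|^2$.

Put $\theta=\frac12\log(1/\rho)$. For any fixed set $A$ we have $\E e^{\theta|I\cap A|}\le e^{\sqrt\rho|A|}$. Apply Markov's inequality and a union bound. Outside an event of probability at most $j_0\sum_{m\ge1}N^{2m-14m}\le N^{-10}$, we have
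\begin{equation}\label{eq:net}
 \theta\,|I\cap A_j(x)|\le4^{j+1}\sqrt\rho\,\|T\|^2+14m\log N
\end{equation}
whenever $j\le j_0$, $\|x\|\le2$, and $x$ is a sum of $m$ steps. This includes $m=0$, since $A_j(0)$ is empty. Assume that \eqref{eq:net} holds.

Let $u\in B^*$ with $\|u\|\le1$, and put $v_i=\langle u,x_i\rangle$. By duality it suffices to bound $\sum_{i\in I}v_i^2$. Consider the potential
\[
 \Psi(x)=\|x\|^2-2\langle u,x\rangle\ge-1.
\]
Start at $x=0$ and run stages $j=1,\dots,j_0$. In stage $j$, as long as some $i$ has $|\langle u-Jx,x_i\rangle|>2^{-j}$, add to $x$ the step $\pm2^{-j}x_i/p$ with the sign of $\langle u-Jx,x_i\rangle$.

By \eqref{eq:smooth}, each such step lowers $\Psi$ by at least $4^{-j}/p$. So every stage ends, and the numbers $n_j$ of steps in the stages satisfy $\sum_jn_j4^{-j}\le p$. Throughout we have $\Psi(x)\le0$, which implies $\|x\|\le2$. The point $x^{(j)}$ reached after stage $j$ is a sum of $m_j=n_1+\dots+n_j$ steps, and
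\[
 \sum_jm_j4^{-j}\le\tfrac43p,\qquad\{i:|v_i|>2^{1-j}\}\subseteq A_j(x^{(j)}).
\]
Since $|v_i|\le1$, a dyadic decomposition and \eqref{eq:net} give
\[
 \sum_{i\in I}v_i^2\le N4^{1-j_0}+\sum_{j\le j_0}4^{2-j}|I\cap A_j(x^{(j)})|
 \le1+\frac{64j_0\sqrt\rho\,\|T\|^2+300p\log N}{\theta}.\qedhere
\]
\end{proof}

We now prove the upper bound. At the cost of a constant factor we may assume that everything is real. To see this, split the coefficients into real and imaginary parts, and replace $\phi_i$ by the function equal to $\sqrt2\operatorname{Re}\phi_i$ and $\sqrt2\operatorname{Im}\phi_i$ on two copies of $\Omega$ of measure $1/2$ each.

Let $t_1,\dots,t_N$ be independent and uniform in $[0,1)$, and let $\tau$ list the indices in increasing order of $t_i$. Let $S$ be the power of two in $[3\log_2N,6\log_2N)$. With probability at least $1-1/(2N)$, the $t_i$ lie in distinct dyadic intervals of length $2^{-S}$.

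For $s\in\{1,2,4,\dots,S/2\}$ and a dyadic interval $Q\subseteq[0,1)$ of length $2^{-s}$, put
\[
 \M_Qa=\max_{t\in2^{-2s}\mathbb Z}\Big|\sum_{i:\ t_i\in Q,\ t_i<t}a_i\phi_i\Big|.
\]
We claim that, with probability at least $1-N^{-10}$,
\begin{equation}\label{eq:local}
 \|\M_Qa\|_{L^2}^2\le C\log N\sum_{i:\ t_i\in Q}a_i^2\qquad\text{for all }a.
\end{equation}
Let $K=2^s$ and $p=2s$, so that $\|\cdot\|_\infty\le\|\cdot\|_p\le\sqrt2\|\cdot\|_\infty$ on $\R^K$. Let $\nu_i\in\{0,\dots,K-1\}$ be the integer formed by the binary digits $s+1,\dots,2s$ of $t_i$. Condition on all the $\nu_i$, and define
\[
 Ta=\frac1{\sqrt2}\Big(\sum_{i:\ \nu_i<j}a_i\phi_i\Big)_{j=1}^K\in L^2(\mu;\ell_p^K).
\]
Then $\|T\delta_i\|\le1$. Also $\|T\|\le s+1$ by the Rademacher--Menshov argument, since each $[0,j)$ is a union of dyadic intervals of distinct lengths. The set $I=\{i:t_i\in Q\}$ depends only on the first $s$ digits, so it is independent of the $\nu_i$. Lemma~\ref{lem:restrict} with $\rho=2^{-s}$ gives
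\[
 \|T|_{\R^I}\|^2\le1+\frac{C\log N}s\big(2s+2^{-s/2}(s+1)^2\big)\le C\log N.
\]
This proves \eqref{eq:local}.

There are at most $2N^3$ intervals $Q$ in all. So with probability at least $1-1/N$, the $t_i$ are separated as above and \eqref{eq:local} holds for every $Q$. Each proper initial segment of $\tau$ is then of the form $\{i:t_i<t\}$ with $t\in2^{-S}\mathbb Z\cap[0,1)$. Let $t^{(s)}$ be $t$ truncated to $s$ binary digits. The interval $[0,t)$ is the disjoint union of $[0,t^{(1)})$ and the intervals $[t^{(s)},t^{(2s)})$. Hence
\[
 \M_\tau a\le\Big|\sum_ia_i\phi_i\Big|+\Big|\sum_{i:\ t_i<1/2}a_i\phi_i\Big|
 +\sum_s\Big(\sum_{|Q|=2^{-s}}(\M_Qa)^2\Big)^{1/2}.
\]
By \eqref{eq:local}, each term of the last sum has $L^2$ norm at most $C\sqrt{\log N}\,\|a\|_2$. There are $\log_2S=O(\log\log N)$ values of $s$. This completes the proof of Theorem~\ref{thm:general}.\qed

\section{Sign-valued systems}\label{sec:signs}

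The examples of Karagulyan \cite{Ka20} and Lewko \cite{Le} decompose a function on a plane according to directions, and their $L^2$ mass is spread over many heights. We also decompose by directions, but we use a high tensor power of a plane over a finite field. The resulting function has modulus one outside a small set.

\begin{proof}[Proof of Theorem~\ref{thm:walsh}]
Let $q$ be the power of two with $2n\le q<4n$. The additive group of $\F_q^2$ is a vector space over $\F_2$, so its characters are Walsh characters. Let $\ell_0,\dots,\ell_q$ be the $\F_q$-lines through the origin. Put $\theta=2\pi/(q+1)$, $\omega=e^{i\theta}$, and
\[
 f_t=\omega^t\Big(\one_{\ell_t}-\frac1q\Big),\qquad0\le t\le q.
\]
The spectrum of $f_t$ consists of the nontrivial characters that are trivial on $\ell_t$. Two different lines span $\F_q^2$, so these spectra are disjoint. We have $\sum_tf_t(0)=0$. For $x\in\ell_u\setminus\{0\}$,
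\begin{equation}\label{eq:three}
 \sum_tf_t(x)=\omega^u,\qquad f_u(x)=\Big(1-\frac1q\Big)\omega^u,\qquad
 \sum_{t<u}f_t(x)=\gamma(u)\omega^u,
\end{equation}
where $\gamma(u)=-q^{-1}\sum_{k=1}^u\omega^{-k}$. Note that $|\gamma|\le1$ and
\[
 \operatorname{Im}\gamma(u)=\frac1q\sum_{k=1}^u\sin k\theta
 =\frac{\cos(\theta/2)-\cos((u+\frac12)\theta)}{2q\sin(\theta/2)}.
\]
The average of this over $0\le u\le q$ is $\cot(\theta/2)/(2q)$. It tends to $1/(2\pi)$, and so exceeds $1/7$ for large $n$.

On $(\F_q^2)^n$ consider the functions $F_{\mathbf t}(x)=\prod_jf_{t_j}(x_j)$, for $\mathbf t\in\{0,\dots,q\}^n$, in lexicographic order. Their spectra are disjoint, and their sum has modulus at most one. So their Walsh coefficients together have $\ell^2$ norm at most one.

Outside a set of measure at most $n/q^2$, every $x_j$ is nonzero and lies on a unique line $\ell_{u_j}$. Conditioned on this, the $u_j$ are independent and uniform. Group the indices $\mathbf t<\mathbf u$ by the first coordinate in which they differ from $\mathbf u$. Then \eqref{eq:three} gives
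\[
 S(x):=\sum_{\mathbf t<\mathbf u}F_{\mathbf t}(x)
 =\omega^{u_1+\dots+u_n}\sum_{j=1}^n\Big(1-\frac1q\Big)^{j-1}\gamma(u_j).
\]
Each factor $(1-1/q)^{j-1}$ lies in $[1/2,1]$. So the imaginary part of the last sum has mean at least $n/14$ and variance at most $n$. By Chebyshev's inequality, $|S|\ge n/20$ outside a set of measure $O(1/n)$.

Expand each $F_{\mathbf t}$ in characters and list its terms consecutively. This gives an ordered series $\sum c_p\chi_p$ which has $S(x)$ as a partial sum at $x$. To get real coefficients, introduce one more binary variable, with character $\xi$. List first the terms $(\operatorname{Re}c_p)\chi_p$ and then the terms $(\operatorname{Im}c_p)\xi\chi_p$, each in the same order as before. Append the unused characters with coefficient zero.

Now $\operatorname{Re}S$ is a partial sum, and $\xi\operatorname{Im}S$ is a difference of two partial sums. So the maximal function is at least $|S|/(2\sqrt2)$, which is at least $n/60$ where $|S|\ge n/20$. Normalizing the coefficients can only increase it. The number of binary variables is $s=2n\log_2q+1\le Cn\log n$.
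\end{proof}

To pass from one ordering to all orderings we follow Lewko, and use his two-permutation lemma.

\begin{lemma}[{Lewko \cite[Lemma 8]{Le}}]\label{lem:two}
Let $m=2^s\ge2$, let $p_1,\dots,p_m$ be an ordering of $\F_2^s$, and let $d\ge Cm^2\log m$. There is a permutation $\sigma$ of $\F_2^d$ with the following property. For every ordering $\tau$ of $\F_2^d$ there is an affine injection $L:\F_2^s\to\F_2^d$ such that $L(p_1),\dots,L(p_m)$ is a subsequence of $\tau$ or of $\sigma\circ\tau$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:signs}(a)]
First let $N=2^d$. Apply Theorem~\ref{thm:walsh} with $n=\lfloor c\log d/\log\log d\rfloor$, where $c$ is small enough that $m\le d^{1/3}$. Then $n\ge c'\lambda(N)$, and Lemma~\ref{lem:two} applies for large $d$. On $Y_d=\F_2^d\times\{0,1\}$ define the ONS $\Phi_d$ by
\[
 \phi_u(x,0)=\chi_u(x),\qquad\phi_u(x,1)=\chi_{\sigma(u)}(x),\qquad u\in\F_2^d.
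\]
In any ordering, the frequencies $L(p_1),\dots,L(p_m)$ occur in this order on one of the two halves of $Y_d$, for some affine injection $L(p)=u_0+Ap$. Give the corresponding functions the coefficients $b_1,\dots,b_m$, and give all others coefficient zero.

We have $\chi_{L(p)}(x)=\chi_{u_0}(x)\chi_p(A^{\mathsf T}x)$, and $A^{\mathsf T}x$ is uniformly distributed. So $\M_\tau a\ge n/60$ on a set of measure $\frac12-O(1/n)\ge\frac13$. For general $N$, take $d=\lfloor\log_2N\rfloor$ and add independent random signs with coefficient zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:signs}(b)]
We complete the systems as in \cite[Section 5]{Le}. Write points of $\Omega_d=Y_d\times\{\pm1\}$ as $(x,\epsilon,\xi)$. The functions $\phi_u$ and $(-1)^\epsilon\phi_u$ form an orthonormal basis of $L^2(Y_d)$. So the Walsh characters of $Y_d$, together with the functions $\xi\phi_u$ and $\xi(-1)^\epsilon\phi_u$, form a $\pm1$-valued orthonormal basis of $L^2(\Omega_d)$ that contains $1$.

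Finite tensor products of these bases form a complete $\pm1$-valued ONS on $\prod_{d\ge d_0}\Omega_d$, where $d_0$ is a large constant. It contains the independent blocks $\xi\Phi_d$. Enumerate it by putting block $d$ in the $2^d$ even positions of $(2^{d+1},2^{d+2}]$ and all other functions in the remaining positions.

Let $w$ and $\tau$ be given. A finite initial segment of $\tau$ meets only finitely many blocks, and $\lambda(4N)\sim\lambda(N)$. So we can choose $d_1<d_2<\cdots$ such that block $d_r$ entirely precedes block $d_{r+1}$ in the ordering $\tau$, and
\[
 w(2^{d_r+2})\le4^{-r}\lambda(2^{d_r})^2.
\]
On block $d_r$ take the coefficients given by (a) for the induced ordering, multiplied by $r/\lambda(2^{d_r})$. Set all other coefficients equal to zero. Then $\sum a_n^2w(n)\le\sum r^24^{-r}<\infty$.

For each $r$ there is an event of probability at least $1/3$, depending only on the coordinate in $\Omega_{d_r}$, on which two partial sums differ by at least $cr$. These events are independent. By the second Borel--Cantelli lemma, the partial sums are unbounded almost everywhere.
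\end{proof}

The same argument proves the statement on Ul'yanov's problem made in the introduction. Realize the examples of Theorem~\ref{thm:walsh} on disjoint sets of Rademacher variables, and multiply each by a further Rademacher variable of its own. Their sizes $m$ are distinct powers of two. Enumerate the Walsh system as $(W_k)$ so that the example of size $m$ occupies, in order, the even positions of $(2m,4m]$. Let $w(k)=o((\log k/\log\log k)^2)$ be positive and nondecreasing. Choosing a sparse sequence of examples and scaling them as above gives a series $\sum a_kW_k$ that diverges almost everywhere although $\sum a_k^2w(k)<\infty$.

\end{document}
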